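\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[lmargin=2.5cm,rmargin=2.5cm,tmargin=3.5cm,bmargin=2.5cm]{geometry}

\newcommand{\Ab}{\mathbf A}
\newcommand{\ab}{\mathbf a}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[GL vortices and the second critical field]{Ginzburg-Landau vortices on both sides of the second critical field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the zeros of minimizers of the two dimensional Ginzburg-Landau functional when the applied field is comparable with the Ginzburg-Landau parameter $\kappa$ and $\kappa\to\infty$. Below the second critical field, the vortices are evenly distributed down to the length $\kappa^{-1}$, and their cores do not grow as the critical field is approached. Above it, they merge into one giant vortex if and only if the sample is a disc. If the boundary is not real analytic, a number of order $\kappa^2$ of vortices remains in every neighborhood of the boundary.
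\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded, simply connected domain with $C^\infty$ boundary. We are concerned with the zeros of the minimizers of the Ginzburg-Landau functional,
\begin{equation}\label{eq:GL}
\mathcal E(\psi,\Ab)=\int_\Omega\Big(|(\nabla-i\kappa H\Ab)\psi|^2-\kappa^2|\psi|^2+\frac{\kappa^2}2|\psi|^4+(\kappa H)^2|\curl\Ab-1|^2\Big)\,dx\,,
\end{equation}
defined on $H^1(\Omega;\C)\times H^1(\Omega;\R^2)$. Here $\psi$ is the order parameter, $\curl\Ab$ is the induced field, $H$ is the strength of the applied field and $\kappa$ is a large material constant. If $(\psi,\Ab)$ is a minimizer and $\psi\not\equiv0$, the zeros $a_j$ of $\psi$ in $\Omega$ are isolated \cite{EMT}. They are the {\it vortices}. We write $d_j$ for the degree of $\psi$ around $a_j$, and we introduce the vortex measure,
$$\mu_\kappa=\frac{2\pi}{\kappa H}\sum_j d_j\,\delta_{a_j}\,.$$

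Two phases occur when $H$ is comparable with $\kappa$ (see \cite{FH,SS2}):
\begin{itemize}
\item below the second critical field $H_{C_2}\sim\kappa$, the whole sample is superconducting;
\item between $H_{C_2}$ and $H_{C_3}\sim\kappa/\Theta_0$, superconductivity survives in a boundary layer of width $\kappa^{-1}$.
\end{itemize}
The constant $\Theta_0\approx0.59$ is the infimum over $\xi\in\R$ of the lowest Neumann eigenvalue of $-\frac{d^2}{dt^2}+(t-\xi)^2$ on the half-line.

For fields well above the first critical field and satisfying $H\ll\kappa$, the measure $\mu_\kappa$ converges to the Lebesgue measure \cite{SS2}. The methods used there rely on the vortex cores being far apart, which is no longer so when $H$ is of order $\kappa$. In that regime, the literature deals mostly with the energy and with $|\psi|$. Below $H_{C_2}$, these are studied in \cite{SS1,AS,FK,Ka,HK}, and $\psi$ is compared with functions of the lowest Landau level in \cite{Al,Ka}. The Abrikosov constant of that level was recently identified in \cite{DS,Ch}, starting from the Fourier certificate of \cite{OA}. Above $H_{C_2}$, the boundary layer is analyzed in \cite{Pa,AH,CR1,CR2}. In particular, it is proved in \cite{CR2} that the degree of $\psi$ on $\partial\Omega$ is asymptotic to $\kappa H|\Omega|/2\pi$. Thus the sample still contains a number of order $\kappa^2$ of vortices. They lie where $\psi$ is exponentially small, and energy estimates do not locate them. Giant vortex solutions in a disc are studied near $H_{C_3}$ in \cite{BPT}.

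In \cite{Ka}, Kachmar proposes the following picture and leaves its verification open. Well below $H_{C_2}$ there should be vortices with cores of size $\kappa^{-1}$. The cores might swell to the size $\kappa^{-1/2}$ as $H$ approaches $H_{C_2}$. Finally, once $\kappa-H\ll\sqrt\kappa$ and the boundary carries most of the energy, all vortices should merge into a giant vortex. In this paper we determine which parts of this picture hold. Our first result concerns the fields below $H_{C_2}$.

\begin{thm}\label{thm:bulk}
Suppose that $H$ is a function of $\kappa$ such that $\liminf H/\kappa>0$ and $\kappa-H\to\infty$. Let $K\subset\Omega$ be compact. There exist $C$ and $\kappa_0$ such that the following is true. If $\kappa\geq\kappa_0$, $(\psi,\Ab)$ is a minimizer of \eqref{eq:GL} and $Q_\ell\subset K$ is a square of side length $\ell\geq\kappa^{-1}$, then
\begin{equation}\label{eq:equi}
\Big|\int\chi\,d\mu_\kappa-\int\chi\,dx\Big|\leq C\kappa^{-1}\ell^2\,\|\nabla\chi\|_\infty\,,\qquad\big(\chi\in C_c^\infty(Q_\ell)\big)\,,
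\end{equation}
and
\begin{equation}\label{eq:core}
\frac1{|Q_\ell|}\int_{Q_\ell}\Big|\log\frac{|\psi|^2}{1-H/\kappa}\Big|\,dx\leq C\,.
\end{equation}
\end{thm}

By \eqref{eq:equi}, the vortices are evenly distributed at every length $\ell\gg\kappa^{-1}$, and every square of side length $C/\kappa$ in $K$ contains one. By \eqref{eq:core}, the cores keep the size $\kappa^{-1}$. The range $1\ll\kappa-H\ll\sqrt\kappa$ is included, so no merging takes place there.

Our main result concerns the fields above $H_{C_2}$. We write $t(x)=\dist(x,\partial\Omega)$.

\begin{thm}\label{thm:main}
Let $H=b\kappa$, where $1<b<\Theta_0^{-1}$ is fixed. The following statements hold for all minimizers $(\psi,\Ab)$ of \eqref{eq:GL}.
\begin{enumerate}
\item Suppose that $\Omega$ is a disc. If $\kappa$ is large, then up to a gauge transformation,
$$\psi=f(r)e^{in\vartheta}\,,\qquad\Ab=\alpha(r)\,e_\vartheta$$
in polar coordinates, with $f(r)>0$ for $r>0$. The only vortex is at the center, and its degree is $n=\kappa H|\Omega|/2\pi+\mathcal O(\kappa)$.
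\item Suppose that $\Omega$ is not a disc. There exists $c>0$ such that, if $\kappa$ is large, then for every disc $D$ of radius $c$,
$$\sum_{a_j\notin D}|d_j|\geq c\,\kappa^2\,.$$
\item Suppose that $\partial\Omega$ is not real analytic. For every $\delta>0$ there exists $c>0$ such that, if $\kappa$ is large,
$$\sum_{t(a_j)<\delta}|d_j|\geq c\,\kappa^2\,.$$
\end{enumerate}
\end{thm}

The giant vortex is therefore special to the disc. In a typical smooth sample, the vortices do not even retreat a fixed distance from the boundary. The last two assertions come from the following description of the limiting vortex distribution.

\begin{thm}\label{thm:limit}
Let $H=b\kappa$ with $1<b<\Theta_0^{-1}$. Every sequence of minimizers with $\kappa\to\infty$ has a subsequence along which
$$\frac1{\kappa H}\log|\psi|\to\Phi\quad\text{in }L^1_{\rm loc}(\Omega)\,,\qquad\mu_\kappa\to\mu\quad\text{in }\mathcal D'(\Omega)\,.$$
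The limits have the following properties.
\begin{enumerate}
\item $\Phi\leq-c\,t^2$ for some $c>0$. If $\Phi$ is extended by zero to $\R^2$, then $\nu=\Delta\Phi+\mathbf 1_\Omega$ is a positive measure carried by $\Omega$. In particular, $\int p\,d\nu=\int_\Omega p\,dx$ for every $p$ harmonic near $\overline\Omega$.
\item There is a measurable function $\theta:\Omega\to[-1,1]$ such that $\mu=1+\Div(\theta\nabla\Phi)$.
\end{enumerate}
\end{thm}

For functions of the lowest Landau level, $\theta=1$ and $\mu=\nu$, by the classical relation between the growth and the zeros of holomorphic functions (compare \cite{SZ}). The order parameter is not holomorphic in any gauge. What survives is the inequality $|\theta|\leq1$, which says that the phase cannot wind faster than the modulus grows. It connects the vortices with quadrature measures and with the Schwarz function of $\partial\Omega$ \cite{Gu,Sh}.

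Several ideas are taken from earlier work. We extend $\psi$ to complex values of one variable by the method of Lewy \cite{Le}, and we count zeros by the formulas of Jensen and Crofton, as is done for nodal sets in \cite{DF}. Gaussian decay for linear magnetic operators goes back to \cite{Er}. In the disc, we use the decoupling of \cite{LM} and the cost function of \cite{AJR,CR1}.

Some questions remain. We do not identify $\mu$ when $\Omega$ is not a disc; for an ellipse, the natural candidate is the semicircle distribution on the focal segment. We do not prove a converse to Theorem~\ref{thm:main}(3). The transition range, where $H/\kappa\to1$ and $\kappa-H$ is bounded from above, is not covered.

We end with some notation. The disc of center $x$ and radius $r$ is $D(x,r)$, and $\nabla^\perp=(-\partial_2,\partial_1)$. If $Q$ is a square, $kQ$ is the concentric square dilated by $k$. The letters $C$ and $c$ stand for positive constants that are independent of $\kappa$ and may change at each occurrence.

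\section{Useful estimates}\label{sec:est}

Throughout, $\kappa$ is large and $H/\kappa$ stays in a compact subset of $(0,\infty)$. We put
$$h=\frac1{\kappa H}\,,\qquad\lambda=\frac\kappa H\,,\qquad\Pi=h\nabla-i\Ab\,,\qquad\Pi_\pm=\Pi_1\pm i\Pi_2\,,\qquad B=\curl\Ab\,.$$
Then $\Pi_\mp\Pi_\pm=\Pi^2\pm hB$. Critical points of \eqref{eq:GL} are smooth in the Coulomb gauge and solve
\begin{equation}\label{eq:EL}
-\Pi^2\psi=h\lambda(1-|\psi|^2)\psi\,,\qquad-\nabla^\perp B=\im(\overline\psi\,\Pi\psi)\qquad\text{in }\Omega\,,
\end{equation}
with the magnetic Neumann condition and $B=1$ on $\partial\Omega$. We say that we use {\it magnetic units} when lengths are measured in units of $\sqrt h$. In these units $h^{-1/2}\Pi$ becomes $\nabla_\Ab=\nabla-i\Ab$, and \eqref{eq:EL} reads
$$-\nabla_\Ab^2\psi=\lambda(1-|\psi|^2)\psi\,,\qquad-\nabla^\perp B=h\im(\overline\psi\,\nabla_\Ab\psi)\,.$$

\subsection{Known bounds}
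The next lemma is taken from \cite[Chapters 10--12]{FH}.

\begin{lem}\label{lem:apriori}
Every solution of \eqref{eq:EL} satisfies $|\psi|\leq1$, $|\Pi\psi|\leq C\sqrt h$ and $\|B-1\|_{C^1(\overline\Omega)}\leq C\sqrt h$.
\end{lem}

Thus the function $X=\max\big(|\psi|,\,h^{-1/2}|\Pi_+\psi|,\,h^{-1/2}|\Pi_-\psi|\big)$ is bounded by a constant $C_0$. In magnetic units and in the Poincar\'e gauge about a point, the equation for $\psi$ is linear with locally bounded coefficients. Interior elliptic estimates then give, for each fixed $\delta\in(0,1]$,
\begin{equation}\label{eq:interior}
X(x)^2\leq C_\delta\,h^{-1}\int_{D(x,\delta\sqrt h)}|\psi|^2\qquad\text{if }t(x)\geq\delta\sqrt h\,.
\end{equation}

We also use the following three results. The first is in \cite{FK}, the second in \cite[Chapter 12]{FH} and the third in \cite{CR2}.

\begin{thm}\label{thm:known}\
\begin{enumerate}
\item If $H/\kappa\to1$ and $\kappa-H\geq1$, then every solution of \eqref{eq:EL} satisfies $|\psi|^2\leq C(1-H/\kappa)$ on $\{t\geq\kappa^{-1/2}\}$.
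\item If $H=b\kappa$ with $b>1$, then every solution of \eqref{eq:EL} satisfies $\int_\Omega e^{c\,t/\sqrt h}|\psi|^2\,dx\leq C\sqrt h$.
\item If $H=b\kappa$ with $1<b<\Theta_0^{-1}$, then for minimizers, $|\psi|$ converges uniformly on $\partial\Omega$ to a positive constant.
\end{enumerate}
\end{thm}

In the last case, Lemma~\ref{lem:apriori} provides $\delta_0\in(0,1)$ such that
\begin{equation}\label{eq:layer}
|\psi|\geq c\qquad\text{on }\{t\leq\delta_0\sqrt h\}\,.
\end{equation}

\subsection{Decay and a Carleman estimate}

\begin{lem}\label{lem:gauss}
Let $H=b\kappa$ with $b>1$. There exists $c>0$ such that, for every compact $K\subset\Omega$ and all small $h$, the solutions of \eqref{eq:EL} satisfy $|\psi|\leq e^{-c\,t^2/h}$ on $K$.
\end{lem}

\begin{proof}
We use magnetic units. Let $m(\tau)$ be the supremum of $|\psi|$ over the points at distance at least $\tau$ from the boundary. Let $r\geq1$, and place the origin at a point whose distance to the boundary is at least $\tau+r+2$. Write $m=m(\tau)$. On $D(0,r+1)$ we have $X\leq Cm$ by \eqref{eq:interior}, hence $|\nabla B|\leq Chm^2$. In the Poincar\'e gauge, $\Ab=\frac12B_0x^\perp+\ab$ with $B_0=B(0)$. Since $hr^2\leq C$, we get $|\ab|+|\Div\ab|\leq Cm^2$ on that disc.

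Let $L=-(\nabla-\frac i2B_0x^\perp)^2$, and let $\zeta$ be a cut-off function with bounded derivatives, equal to $1$ on $D(0,r)$ and supported in $D(0,r+1)$. Then
$$|(L-\lambda)(\zeta\psi)|\leq Cm^3+Cm\,\mathbf 1_{\{|x|\geq r\}}\,.$$
We have $B_0-\lambda\geq c$. By Mehler's formula, the kernel $G$ of $(L-\lambda)^{-1}$ satisfies, for all $\varrho\geq0$,
$$\int_{|x|\geq\varrho}|G(0,x)|\,dx\leq\int_0^\infty\frac{e^{\lambda s}}{\cosh B_0s}\,e^{-\frac14B_0\varrho^2\coth B_0s}\,ds\leq Ce^{-\varrho^2/5}\,.$$
Consequently,
$$m(\tau+r+2)\leq C_1\big(m(\tau)^3+e^{-r^2/5}\big)\,.$$

Fix $\beta\geq1$ with $2C_1\leq e^\beta$, and let $\tau_0=\frac12h^{-1/2}\dist(K,\partial\Omega)$. By Theorem~\ref{thm:known}(2) and \eqref{eq:interior}, $m(\tau_0)\leq e^{-\beta}$ for small $h$. Put $\tau_{k+1}=\tau_k+(15\cdot2^k\beta)^{1/2}+2$. Induction gives $m(\tau_k)\leq e^{-2^k\beta}$, while $\tau_k-\tau_0\leq C2^{k/2}$. Hence $m(\tau_0+s)\leq e^{-cs^2}$ for large $s$, which proves the lemma.
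\end{proof}

\begin{lem}\label{lem:carleman}
Let $U\subset\Omega$ be open and $\tau>0$. Let $\Lambda\in C^\infty(U;\R)$ satisfy $\Delta\Lambda\leq-1-2\tau$ and $|\nabla\Lambda|\geq\tau$. If $h$ is small, then for all solutions of \eqref{eq:EL} and all $\zeta\in C_c^\infty(U)$,
$$h\,\|e^{-\Lambda/h}\zeta\psi\|_2^2\leq C_\tau\,\|e^{-\Lambda/h}[\Pi^2,\zeta]\psi\|_2^2\,.$$
\end{lem}

\begin{proof}
Let $T_\pm=e^{-\Lambda/h}\Pi_\pm e^{\Lambda/h}=\Pi_\pm+\omega_\pm$, where $\omega_\pm=\partial_1\Lambda\pm i\partial_2\Lambda$. Then $T_\pm^*=-\Pi_\mp+\omega_\mp$ and $[T_\pm^*,T_\pm]=2h(\mp B-\Delta\Lambda)\geq2h\tau$. Therefore
$$\|T_\pm w\|_2^2\geq\|T_\pm^*w\|_2^2+2h\tau\|w\|_2^2\,,\qquad\big(w\in C_c^\infty(U)\big)\,.$$
Let $u=e^{-\Lambda/h}\zeta\psi$. Since $2\omega_+=T_++T_-^*$, two applications of this inequality give
$$2\tau^2\|u\|_2^2\leq\|T_+u\|_2^2+\|T_-u\|_2^2\leq\frac1{2h\tau}\Big(\|T_-T_+u\|_2^2+\|T_+T_-u\|_2^2\Big)\,.$$
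By \eqref{eq:EL}, $|T_\mp T_\pm u|\leq e^{-\Lambda/h}|[\Pi^2,\zeta]\psi|+Ch|u|$. The contribution of the last term is absorbed by the left side when $h$ is small.
\end{proof}

\subsection{Holomorphic extension}
In the next lemma, $(x_1,x_2)$ is any positively oriented Cartesian coordinate system.

\begin{lem}\label{lem:lewy}
There exists $C$ such that the following is true for small $h$. Let $(\psi,\Ab)$ solve \eqref{eq:EL}, let $\mathcal R=I\times[x_2-\eta,x_2+\eta]\subset\Omega$ be a closed rectangle, and choose a gauge in which $A_1=0$ on $\mathcal R$. Suppose that
$$e^{\eta^2/h+C\eta/\sqrt h}\,\max_{\mathcal R}X<2C_0\,.$$
Then $s\mapsto\psi(s,x_2)$ extends holomorphically to the points $s+iy$ with $s$ interior to $I$ and $|y|<\eta$, and
\begin{equation}\label{eq:lewy}
|\psi(s+iy,x_2)|\leq e^{y^2/h+C|y|/\sqrt h}\max_{|x_2'-x_2|\leq|y|}X(s,x_2')\,.
\end{equation}
\end{lem}

\begin{proof}
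We use magnetic units. Let $a=A_2$, $p=(\partial_1+i\partial_2+a)\psi$ and $q=(\partial_1-i\partial_2-a)\psi$, so that $X=\max(|\psi|,|p|,|q|)$. The equations give
\begin{align*}
\partial_1\psi&=\tfrac12(p+q)\,,\qquad\partial_1a=B\,,\qquad\partial_1B=\tfrac h2\re\big(\overline\psi(p-q)\big)\,,\\
\partial_1p&=i\partial_2p+ap+(B-\lambda+\lambda|\psi|^2)\psi\,,\\
\partial_1q&=-i\partial_2q-aq+(-B-\lambda+\lambda|\psi|^2)\psi\,.
\end{align*}
We add the conjugate equations and regard $U=(\psi,p,q,\overline\psi,\overline p,\overline q,a,B)$ as a vector in $\C^8$. Then $\partial_1U=iS\partial_2U+N(U)$, where $S$ is a constant diagonal matrix with entries in $\{0,\pm1\}$ and $N$ is a complex polynomial map.

For each $s\in I$ we solve the semilinear hyperbolic problem
$$\partial_yU=-S\partial_2U+iN(U)\,,\qquad U|_{y=0}=U(s,\cdot)\,,$$
by the method of characteristics, in the domain of dependence of $[x_2-\eta,x_2+\eta]$. The solution is smooth in all variables, including $s$, for as long as it stays bounded.

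Suppose that, up to a height $y$, we have $|B|\leq2$ and the first six components are bounded by $2C_0$. Since $\partial_ya=iB$ and $a$ is real at $y=0$, we get $|\im a|\leq2|y|$. The real part of $a$ only changes the phases of $p$, $q$ and their conjugates. Thus, along its characteristic, the modulus of each of the first six components grows at a rate at most $(2|y|+C)$ times the largest of them. Gronwall's lemma gives the bound \eqref{eq:lewy} for all six. Moreover $|\partial_yB|\leq Ch$ and $|y|\leq Ch^{-1/2}$, so $B$ stays close to $1$. By the hypothesis, the assumed bounds are never attained. Hence the solution exists in the whole domain of dependence and satisfies \eqref{eq:lewy}.

Finally, $\partial_yU-i\partial_sU$ solves the linearized hyperbolic system and vanishes at $y=0$. It vanishes identically, so $U$ is holomorphic in $s+iy$.
\end{proof}

\begin{lem}\label{lem:jensen}
Let $I\subset\R$ be a compact interval and $\eta>0$. Let $f\not\equiv0$ be holomorphic with $|f|\leq1$ in $\{s+iy:\dist(s,I)<2\eta,\ |y|<2\eta\}$.
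\begin{enumerate}
\item For every $s_0\in I$, we have $|I|^{-1}\int_I|\log|f||\,ds\leq C\,|\log|f(s_0)||$, where $C$ depends only on $|I|/\eta$.
\item Let $0\leq\chi\in C_c^\infty(\R)$, and suppose that $I$ contains the $\eta$-neighborhood of $\supp\chi$. Then, with an absolute constant $C$,
$$\int\chi\,\Big|\im\frac{f'}f\Big|\,ds\leq\frac1\eta\int\chi(s)\log\frac{2\max_\pm|f(s\pm i\eta)|}{|f(s)|}\,ds+C\eta\|\chi''\|_\infty\int_I\big(1+|\log|f||\big)\,ds\,.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) The function $-\log|f|$ is nonnegative and superharmonic, so it is the sum of a nonnegative harmonic function and a Green potential. Harnack's inequality handles the first. For the second, note that the Green function $G$ of the rectangle satisfies $|I|^{-1}\int_IG(s,z)\,ds\leq CG(s_0,z)$ for every pole $z$. Indeed, for $z$ near $I$ the left side is bounded from above and the right side from below, and for the other $z$ this is Harnack's inequality.

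(2) For $\gamma\in(0,\pi)$, let $f_\gamma(z)=\frac1{2i}\big(e^{-i\gamma}f(z)-e^{i\gamma}\overline{f(\overline z)}\big)$. On the real axis $f_\gamma=\im(e^{-i\gamma}f)$. The change of variable formula for $\arg f$ gives
$$\int\chi\,|\im(f'/f)|\,ds\leq\int_0^\pi\sum_{s\in\R,\ f_\gamma(s)=0}\chi(s)\,d\gamma\,.$$
We test the measure $\Delta\log|f_\gamma|$ against $\chi(s)(\eta-|y|)_+$ and keep only the real zeros. This yields
$$2\pi\eta\sum_{s\in\R,\ f_\gamma(s)=0}\chi(s)\leq2\int\chi(s)\log\frac{\max_\pm|f(s\pm i\eta)|}{|f_\gamma(s)|}\,ds+\eta\|\chi''\|_\infty\iint_{\supp\chi\times(-\eta,\eta)}|\log|f_\gamma||\,.$$
Since $\log|f_\gamma|\leq0$, the mean value inequality on the discs $D(s,2\eta)$, $s\in I$, bounds the double integral by $C\eta\int_I|\log|f_\gamma||\,ds$. It remains to integrate in $\gamma$, using $\int_0^\pi\log|f_\gamma(s)|\,d\gamma=\pi\log(|f(s)|/2)$.
\end{proof}

\section{The limiting problem}\label{sec:limit}

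In this section $H=b\kappa$ with $1<b<\Theta_0^{-1}$, and we consider a sequence of minimizers with $h\to0$.

\subsection{The rate of decay}
Let $\Phi_h=h\log|\psi|$. By the sequential compactness of $\Gamma$-convergence, we may pass to a subsequence and find an upper semicontinuous function $\Phi:\overline\Omega\to[-\infty,0]$ such that, for every $x\in\overline\Omega$,
\begin{equation}\label{eq:gamma}
\begin{aligned}
&\limsup\Phi_h(x_h)\leq\Phi(x)&&\text{for every sequence }x_h\to x\,,\\
&\lim\Phi_h(x_h)=\Phi(x)&&\text{for some sequence }x_h\to x\,.
\end{aligned}
\end{equation}
By \eqref{eq:interior}, the first line also holds for $h\log X$, provided that $t(x_h)\geq c\sqrt h$. Lemma~\ref{lem:gauss} and \eqref{eq:layer} give
\begin{equation}\label{eq:Phi}
\Phi\leq-c\,t^2\quad\text{in }\Omega\,,\qquad\Phi=0\quad\text{on }\partial\Omega\,.
\end{equation}
We extend $\Phi$ by zero to $\R^2$.

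\begin{prop}\label{prop:sub}
The function $\Phi+\frac14|x|^2$ is subharmonic in $\R^2$.
\end{prop}

\begin{proof}
Let $\Lambda$ be a smooth function such that $\Phi-\Lambda$ has a local maximum, equal to $0$, at a point $x_0$. It suffices to show that $\Delta\Lambda(x_0)\geq-1$ (see \cite[Section 3.2]{Ho}). Suppose that $\Delta\Lambda(x_0)<-1$. Then $x_0\in\overline\Omega$, because $\Phi$ vanishes outside. We first prove that $\nabla\Lambda(x_0)=0$.

{\it Step 1.} Suppose that $x_0\in\Omega$ and $\nabla\Lambda(x_0)\neq0$. Adding $|x-x_0|^4$ to $\Lambda$, we make the maximum strict. We apply Lemma~\ref{lem:carleman} in a small disc about $x_0$, with a fixed $\zeta$ equal to $1$ near $x_0$. By the first line of \eqref{eq:gamma}, the right side is at most $e^{-c/h}$. By the second line and \eqref{eq:interior}, the left side is at least $e^{-o(1)/h}$. This is a contradiction.

{\it Step 2.} Suppose that $x_0\in\partial\Omega$ and $\nabla\Lambda(x_0)\neq0$. Since $\Lambda\geq0$ outside $\Omega$ near $x_0$, this gradient is a positive multiple of the outer normal. Let $(s,t)$ be boundary coordinates centered at $x_0$. There exist $\alpha,C_1>0$ such that $\Phi\leq-2\alpha t+C_1s^2$ in $\overline\Omega$ near $x_0$. Fix a smooth function $\beta\geq0$ which vanishes on $[-\frac12,\frac12]$ and exceeds $4C_1$ outside $(-1,1)$. Put
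$$\Lambda_1=-\alpha t-Mt^2+r^2\beta(s/r)\qquad\text{on }U=\{|s|<2r,\ 0<t<2r\}\,.$$
We choose $M$ large and then $r$ small. Then $\Delta\Lambda_1\leq-2$ and $|\nabla\Lambda_1|\geq\alpha$ on $U$. Moreover,
$$\Phi-\Lambda_1\leq-\tfrac12\alpha t+C_1s^2-r^2\beta(s/r)\leq-c$$
at the points of $\overline U$ where $|s|\geq r$ or $t\geq r$.

We apply Lemma~\ref{lem:carleman} with the weight $\Lambda_1$ and $\zeta=\zeta_1(s,t)\,\zeta_2\big(t/(\delta_0\sqrt h)\big)$. Here $\zeta_1$ is a fixed cut-off function equal to $1$ where $|s|,t\leq r$, while $\zeta_2=0$ on $[0,\frac14]$ and $\zeta_2=1$ on $[\frac12,\infty)$. The terms containing derivatives of $\zeta_1$ are at most $e^{-c/h}$. The other terms on the right side are supported where $t\leq\frac12\delta_0\sqrt h$, so they are at most $Ce^{\alpha\delta_0/\sqrt h}$. On the left side we keep the region where $|s|\leq r/2$ and $\frac34\delta_0\sqrt h\leq t\leq\delta_0\sqrt h$. By \eqref{eq:layer}, it contributes at least $ch^{3/2}e^{3\alpha\delta_0/(2\sqrt h)}$. This is again a contradiction.

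{\it Step 3.} We have shown that a test function whose Laplacian is less than $-1$ can touch $\Phi$ from above only at one of its critical points. We exclude this by a translation argument familiar from the theory of viscosity solutions. We may assume that $\Lambda$ is a quadratic polynomial with invertible Hessian and that the maximum is strict. Then $x_0$ is the only critical point of $\Lambda$. For small $y$, the maximum of $\Phi-\Lambda(\cdot-y)$ over a fixed small disc about $x_0$ is finite and is attained in the interior. It must therefore be attained at $x_0+y$. Hence, for all small $y$ and $y'$,
$$\Phi(x_0+y')-\Phi(x_0+y)\leq\Lambda(x_0+y'-y)-\Lambda(x_0)\,.$$
Exchanging $y$ and $y'$ and adding, we find that the Hessian of $\Lambda$ is nonnegative. This contradicts $\Delta\Lambda<-1$.
\end{proof}

It follows that $\nu=\Delta\Phi+\mathbf 1_\Omega$ is a positive measure supported in $\overline\Omega$. Since $\Phi$ has compact support, $\nu$ has mass $|\Omega|$ and
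\begin{equation}\label{eq:newton}
\Phi=\frac1{2\pi}\log|\cdot|*(\nu-\mathbf 1_\Omega)\in W^{1,1}(\R^2)\,.
\end{equation}
Let $y\in\partial\Omega$. Since $\Phi\leq0=\Phi(y)$, the mean value inequality gives
\begin{equation}\label{eq:mean}
\int_{D(y,r)}|\Phi|\,dx\leq Cr^4\,.
\end{equation}
A subharmonic function $u$ satisfies $\int_{D(y,r)}|\nabla u|\leq Cr^{-1}\int_{D(y,2r)}|u|$. Applying this to $\Phi+\frac14|x-y|^2$ and covering the boundary by such discs, we obtain
\begin{equation}\label{eq:collar}
\int_{\{t<r\}}\big(|\Phi|+|\nabla\Phi|\big)\,dx\leq Cr^2\,.
\end{equation}
Let $\chi_r\in C_c^\infty(\Omega)$ be equal to $1$ on $\{t\geq r\}$, with $0\leq\chi_r\leq1$ and $|\nabla\chi_r|\leq C/r$. By \eqref{eq:collar}, $\int\chi_r\,d\nu\to|\Omega|$ as $r\to0$. Thus $\nu(\partial\Omega)=0$.

\subsection{Rigidity}

\begin{prop}\label{prop:rigid}
Let $\theta:\Omega\to[-1,1]$ be measurable, and let $\mu=1+\Div(\theta\nabla\Phi)$ in $\mathcal D'(\Omega)$.
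\begin{enumerate}
\item If the support of $\mu$ contains at most one point, then $\Omega$ is a disc.
\item If $\mu=0$ in $\{0<t<\delta\}$ for some $\delta>0$, then $\partial\Omega$ is real analytic.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:collar}, $\langle\mu,\chi_r\rangle\to|\Omega|$ as $r\to0$. In both cases $\mu$ has compact support in $\Omega$, so
\begin{equation}\label{eq:mass}
\langle\mu,\chi\rangle=|\Omega|\qquad\text{if }\chi\in C_c^\infty(\Omega)\text{ equals $1$ near }\supp\mu\,.
\end{equation}
We identify $\R^2$ with $\C$ and put $\mathcal S=\overline z+4\partial_z\Phi$. This function is holomorphic in $\Omega\setminus\supp\nu$. If $\nu$ vanishes near $\partial\Omega$, then $\Phi$ is $C^1$ near $\partial\Omega$ by \eqref{eq:newton}, and $\mathcal S=\overline z$ on $\partial\Omega$.

(1) By \eqref{eq:mass}, the support of $\mu$ is a point $a\in\Omega$. We take $\chi$ supported in $D(a,r)$, with $|\nabla\chi|\leq(1+r)/r$. Using \eqref{eq:newton}, we get
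$$|\Omega|\leq\int\Big(\frac1r\int_{D(a,r)}\frac{dx}{2\pi|x-y|}\Big)\,d\nu(y)+Cr\,.$$
The expression in parentheses is at most $1$, and it tends to $0$ with $r$ if $y\neq a$. Hence $\nu(\{a\})\geq|\Omega|$, that is, $\nu=|\Omega|\delta_a$. The function $(z-a)(\mathcal S-\overline a)$ is then holomorphic in $\Omega$ and equals $|z-a|^2$ on $\partial\Omega$. Being real on the boundary, it is constant. So $\Omega$ is a disc.

(2) Let $Y=(1-\theta)\nabla\Phi$, so that $\Div Y=\nu-\mu$ in $\Omega$. By \eqref{eq:Phi}, there exists $\tau>0$ such that $\Phi\leq-2\tau$ on $\{t\geq\delta/3\}$.

{\it Step 1: $Y=0$ a.e. on $\{-\tau<\Phi<0\}$.} Let $\Phi^\varepsilon$ be the convolution of $\Phi$ with a radial mollifier supported in $D(0,\varepsilon)$. Let $g$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-\tau]$ and to $1$ near $0$. By \eqref{eq:mean}, $\Phi^\varepsilon\geq-C\varepsilon^2$ within distance $\varepsilon$ of $\partial\Omega$. Thus, for small $\varepsilon$, the function $\chi=1-g(\Phi^\varepsilon)$ belongs to $C_c^\infty(\Omega)$ and equals $1$ on $\{t\geq\delta/2\}$. Since $\nu$ has mass $|\Omega|$, \eqref{eq:mass} gives
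$$0\geq\langle\nu-\mu,\chi\rangle=\int_\Omega(1-\theta)\,g'(\Phi^\varepsilon)\,\nabla\Phi\cdot\nabla\Phi^\varepsilon\,dx\,.$$
Therefore
\begin{equation}\label{eq:moll}
\int_\Omega(1-\theta)\,g'(\Phi^\varepsilon)|\nabla\Phi^\varepsilon|^2\,dx\leq2\int_\Omega g'(\Phi^\varepsilon)\,|\nabla\Phi^\varepsilon|\,|\nabla\Phi-\nabla\Phi^\varepsilon|\,dx\,.
\end{equation}
Let $\widetilde\nu=\nu+\mathbf 1_\Omega$. By \eqref{eq:newton} and Newton's theorem,
$$|\nabla\Phi-\nabla\Phi^\varepsilon|(x)\leq\int_{D(x,\varepsilon)}\frac{d\widetilde\nu(y)}{|x-y|}\,,\qquad|\nabla\Phi^\varepsilon|(x)\leq C\int\frac{d\widetilde\nu(y)}{\varepsilon+|x-y|}\,.$$
So the right side of \eqref{eq:moll} is at most
$$C\int\ \sup_{D(y,\varepsilon)}\Big(\varepsilon\,g'(\Phi^\varepsilon)|\nabla\Phi^\varepsilon|\Big)\,d\widetilde\nu(y)\,.$$
The integrand is bounded. It tends to $0$ with $\varepsilon$ if $y$ is not an atom of $\nu$. If $y$ is an atom, then $\Phi(y)=-\infty$, and the integrand vanishes for small $\varepsilon$ by upper semicontinuity. Dominated convergence and Fatou's lemma now give $(1-\theta)g'(\Phi)|\nabla\Phi|^2=0$ a.e. Since $g$ is arbitrary, Step 1 follows.

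{\it Step 2: $\nu$ vanishes near $\partial\Omega$.} Let $r<\delta$ be small. By \eqref{eq:collar}, there is a set $T\subset(0,r)$ of positive measure such that $\int_{\{t=\varrho\}}(|\Phi|+|\nabla\Phi|)\leq Cr$ for $\varrho\in T$. For a.e. such $\varrho$, the Sobolev inequality on the closed curve $\{t=\varrho\}$ gives $|\Phi|\leq Cr<\tau$ there. By \eqref{eq:Phi} and Step 1, $Y=0$ a.e. on $\{t\in T\}$. Let $\zeta(x)=|T\cap(t(x),\infty)|$. This Lipschitz function is supported in $\{t\leq r\}$, it is positive near $\partial\Omega$, and $Y\cdot\nabla\zeta=0$ a.e. Testing $\Div Y=\nu$ against $\zeta\chi_{r'}$ and using \eqref{eq:collar}, we get $\int\zeta\chi_{r'}\,d\nu\leq Cr'$. We let $r'\to0$ and recall that $\nu(\partial\Omega)=0$.

{\it Step 3.} Let $\varphi$ be a conformal map of the unit disc onto $\Omega$. It extends to a diffeomorphism of the closures. By Step 2, the function $w\mapsto\overline{\mathcal S(\varphi(1/\overline w))}$ is holomorphic just outside the unit circle and agrees with $\varphi$ on the circle. So $\varphi$ extends holomorphically across the circle, and $\partial\Omega$ is real analytic.
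\end{proof}

\section{Vortices in small squares}\label{sec:squares}

For a minimizer, we introduce the gauge invariant vector field
$$v=\im\frac{\Pi\psi}\psi=h\nabla\arg\psi-\Ab\,.$$
In a gauge where $A_1=0$, we have $v_1=h\im(\partial_1\psi/\psi)$. The estimates below show that $v\in L^1_{\rm loc}(\Omega)$. We may therefore apply Stokes' formula outside small discs about the zeros, with radii $r\to0$ chosen so that $r\oint|v|\to0$. This gives
\begin{equation}\label{eq:curl}
\mu_\kappa=B+\curl v\qquad\text{in }\mathcal D'(\Omega)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
Let $\epsilon=1-H/\kappa\gg\kappa^{-1}$. On a fixed neighborhood of $K$ we have $X\leq C\sqrt\epsilon$. This follows from Theorem~\ref{thm:known}(1) and \eqref{eq:interior} along sequences with $\epsilon\to0$, and it is trivial along sequences with $\epsilon\geq c$.

We use magnetic units and place the origin at a point of $K$. The second variation at a minimizer is nonnegative, so for every test function $\varphi$,
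$$\int|\nabla_\Ab\varphi|^2\geq\lambda\int(1-3|\psi|^2)|\varphi|^2\,.$$
In the Poincar\'e gauge, $|\Ab-\frac12x^\perp|\leq C|x|/\kappa$. We take for $\varphi$ the Gaussian $e^{-|x|^2/4}$, cut off at distance $c\kappa$. The left side is then at most $(1+C/\kappa)\|\varphi\|_2^2$. Since $\lambda^{-1}=1-\epsilon$, we get
$$3\int|\psi|^2|\varphi|^2\geq\frac\epsilon2\,\|\varphi\|_2^2\,.$$
As $|\psi|^2\leq C\epsilon$ on the support of $\varphi$, there is a constant $L\geq4$ such that the square $Q$ of side length $L$ centered at the origin contains a point $x^*$ with $|\psi(x^*)|^2\geq\epsilon/12$.

Lemma~\ref{lem:lewy} applies with a small constant $\eta$. Hence $f=\psi/(C\sqrt\epsilon)$ satisfies the hypotheses of Lemma~\ref{lem:jensen} on every horizontal or vertical section of $Q$, in the corresponding gauge. We apply part (1) of that lemma on the horizontal line through $x^*$, and then on every vertical line. Since $|f|$ does not depend on the gauge, we obtain $\int_Q|\log|f||\leq C$. Part (2), integrated over the lines in each of the two directions, now gives $\int_{\frac12Q}|\im(\nabla_\Ab\psi/\psi)|\leq C$.

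We return to the original units and cover $Q_\ell$ by such squares. The first bound gives \eqref{eq:core}. The second gives $\int_{Q_\ell}|v|\,dx\leq C\ell^2\sqrt h$, and \eqref{eq:equi} follows from \eqref{eq:curl} and Lemma~\ref{lem:apriori}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\Phi$ be the function constructed in Section~\ref{sec:limit}, where assertion (1) was proved for it. By Lemma~\ref{lem:gauss} and \eqref{eq:interior}, $X\leq e^{-c/h}$ on each compact subset of $\Omega$. On such a set, Lemma~\ref{lem:lewy} therefore applies with a small $\eta$ that is independent of $h$, and the extensions are bounded by $1$.

{\it Step 1: $\Phi_h\to\Phi$ in $L^1_{\rm loc}(\Omega)$.} Let $Q$ be a closed square of small side length $r$ in a fixed compact set. Put $M=\max_{4Q}\Phi+2r^2$. By \eqref{eq:lewy} and \eqref{eq:gamma}, if $h$ is small, then $f=e^{-M/h}\psi$ satisfies the hypotheses of Lemma~\ref{lem:jensen} on every horizontal or vertical section of $2Q$, with $\eta=r/2$. By \eqref{eq:gamma}, there are points $x_h\in2Q$ with $\Phi_h(x_h)\to\max_Q\Phi$. Applying Lemma~\ref{lem:jensen}(1) twice, as in the previous proof, we get
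$$\limsup\int_Q(M-\Phi_h)\,dx\leq C|Q|\big(M-\max_Q\Phi\big)\leq C\int_Q(M-\Phi)\,dx\,.$$
The mean value inequality and Poincar\'e's inequality bound the last integral by $Cr\int_{16Q}|\nabla\Phi|+Cr^4$. Since $\Phi_h$ and $\Phi$ are at most $M$ on $Q$, the same bound holds for $\limsup\int_Q|\Phi_h-\Phi|$. We sum over a grid of squares and let $r\to0$.

{\it Step 2: the bound on $v$.} Fix Cartesian coordinates, and let $0\leq\chi\in C_c^\infty(\Omega)$ be supported in a small square. We apply Lemma~\ref{lem:jensen}(2) to $\psi$ on each horizontal line, multiply by $h$ and integrate in $x_2$. By \eqref{eq:lewy},
$$\int\chi|v_1|\,dx\leq\frac1\eta\int\chi\Big(\max_{|y|\leq\eta}h\log X(x_1,x_2+y)-\Phi_h(x)+\eta^2+C\sqrt h\Big)\,dx+C_\chi\eta\,.$$
In the last term we used the local $L^1$ bound on $\Phi_h$. We let $h\to0$, using \eqref{eq:gamma}, Fatou's lemma and Step 1. This gives
$$\limsup\int\chi|v_1|\,dx\leq\int\chi\,\frac{\max_{|y|\leq\eta}\Phi(x_1,x_2+y)-\Phi(x)}\eta\,dx+C_\chi\eta\,.$$
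By Proposition~\ref{prop:sub}, $\Phi$ is the precise representative of its class in $W^{1,1}$, so it is absolutely continuous on almost every vertical line. As $\eta\to0$, the quotient converges a.e. to $|\partial_2\Phi|$. It is dominated by $\eta^{-1}\int_{-\eta}^\eta|\partial_2\Phi(x_1,x_2+y)|\,dy$, which converges in $L^1$. Since the coordinates are arbitrary, we conclude that for every unit vector $e$,
$$\limsup\int\chi\,|v\cdot e|\,dx\leq\int\chi\,|\nabla^\perp\Phi\cdot e|\,dx\,.$$

Thus $v$ is bounded in $L^1_{\rm loc}(\Omega)$, and a subsequence converges weakly, in the sense of measures, to a limit $v_\infty$. The last inequality shows that $v_\infty$ is a function and that, almost everywhere, $|v_\infty\cdot e|\leq|\nabla^\perp\Phi\cdot e|$ for all $e$. Hence $v_\infty=\theta\nabla^\perp\Phi$ with $|\theta|\leq1$. Passing to the limit in \eqref{eq:curl}, we obtain $\mu_\kappa\to1+\Div(\theta\nabla\Phi)$.
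\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assertions (2) and (3)]
If the conclusion of (2) fails, there is a sequence of minimizers, and a sequence of discs $D$ with radii tending to $0$, such that the total variation of $\mu_\kappa$ outside $D$ tends to $0$. Along a subsequence, the limit $\mu$ in Theorem~\ref{thm:limit} is supported in at most one point. By Proposition~\ref{prop:rigid}(1), $\Omega$ is a disc. If the conclusion of (3) fails, we obtain in the same way a limit $\mu$ that vanishes in $\{0<t<\delta\}$. By Proposition~\ref{prop:rigid}(2), $\partial\Omega$ is real analytic.
\end{proof}

\section{The disc}\label{sec:disc}

In this section $\Omega$ is a disc and $H=b\kappa$ with $1<b<\Theta_0^{-1}$. We use magnetic units. The sample becomes $D(0,R)$, with $R$ comparable to $h^{-1/2}$, and
$$\mathcal E(\psi,\Ab)=\int_{D(0,R)}\Big(|\nabla_\Ab\psi|^2-\lambda|\psi|^2+\frac\lambda2|\psi|^4+h^{-1}(\curl\Ab-1)^2\Big)\,dx\,.$$
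For $n\in\mathbb Z$, let $e(n)$ be the minimum of $\mathcal E$ over the configurations $(\psi_*,\Ab_*)=(f(r)e^{in\vartheta},\alpha(r)e_\vartheta)$ with $f\geq0$. Let $e_*=\inf_ne(n)$.

Since $\lambda>\Theta_0$, there exist $\xi\in\R$ and $g\in C_c^\infty([0,\infty))$ such that $\int_0^\infty(g'^2+(t-\xi)^2g^2)\,dt<\lambda\int_0^\infty g^2\,dt$. We take $n=\lfloor R^2/2-\xi R\rfloor$, $\alpha=r/2$, and for $f$ a small multiple of $|g(R-r)|$. This shows that $e_*\leq-cR$.

If $e(n)<0$, a minimizer for $e(n)$ solves \eqref{eq:EL} and has $f>0$ on $(0,R]$. We write
$$V=\frac nr-\alpha\,,\qquad B_*=\curl\Ab_*\,,\qquad F(r)=\int_0^rVf^2\,ds\,.$$
The equations become
\begin{equation}\label{eq:radial}
-f''-\frac{f'}r+V^2f=\lambda(1-f^2)f\,,\quad f'(R)=0\,,\quad(rV)'=-rB_*\,,\quad B_*-1=h\big(F(R)-F\big)\,.
\end{equation}

\begin{lem}\label{lem:radial}
Let $M$ be fixed and suppose that $e(n)\leq e_*+M/R$. If $\kappa$ is large, then $n=R^2/2+\mathcal O(R)$ and
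\begin{equation}\label{eq:FR}
|F(R)|\leq\frac CR\,,\qquad e(n+k)\leq e(n)+\frac{Ck^2}R\quad(k\in\mathbb Z)\,.
\end{equation}
Moreover $2|F|\leq f^2$ on $[0,R]$, and there exists $\delta\in(0,\delta_0]$, independent of $\kappa$, such that $f^2-2|F|\geq c$ on $[R-\delta,R]$.
\end{lem}

\begin{proof}
Multiplying the equation by $f$, we get $-\frac\lambda2\int f^4\,dx\leq e(n)\leq-cR$. By Theorem~\ref{thm:known}(2), there is a radius at bounded distance from $R$ where $f\geq c$. Since $|V|f\leq C$ by Lemma~\ref{lem:apriori}, $V$ is bounded at that radius. By \eqref{eq:radial}, it is then bounded on every interval $[R-L,R]$ with $L$ fixed. There the equation for $f$ is linear with bounded coefficients, and $f'(R)=0$. It follows that $f(R)\geq c$.

Next, $rV(r)=RV(R)+\int_r^RsB_*\,ds$ and $B_*=1+\mathcal O(1/R)$. This gives $n=R^2/2+\mathcal O(R)$, and $rV\geq cR^2$ for $r\leq R/2$. Since $\int V^2f^2\,dx\leq\lambda\int f^2\,dx\leq CR$, we obtain $\int_0^Rf^2r^{-1}\,dr\leq C/R$. Using $(f,\alpha)$ as a test configuration for $e(n+k)$, we get
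$$e_*\leq e(n+k)\leq e(n)+4\pi kF(R)+Ck^2/R\,.$$
The choices $k=\pm1$ give the first bound in \eqref{eq:FR}, and the second follows.

Let $P_\pm=\frac12f^2\pm F$ and $z_\pm=f'/f\pm V$. Then $P_\pm(0)=0$ and $P_\pm'=f^2z_\pm$. A computation from \eqref{eq:radial} gives
$$(rP_\pm')'=rf^2\Big(z_\pm^2\mp B_*-\lambda(1-f^2)\Big)\,.$$
Since $B_*>\lambda$, the function $rP_-'$ increases from $0$, and so $P_-\geq0$. At an interior critical point of $P_+$ we have $P_+''<0$, so $P_+$ has no interior minimum. As $P_+(R)>0$, we get $P_+\geq0$. Thus $2|F|\leq f^2$. The last assertion follows from $f(R)\geq c$, $|F(R)|\leq C/R$ and $|f'|+|F'|\leq C$.
\end{proof}

Now let $(\psi,\Ab)$ be a minimizer of $\mathcal E$, and let $n$ be as in Lemma~\ref{lem:radial}. We write $\psi=\psi_*u$ and $\Ab=\Ab_*+\ab$. In the annulus $\mathcal A=\{R-\delta<r<R\}$ we have $c\leq|u|\leq C$, by \eqref{eq:layer}. Let $m$ be the degree of $u$ on the boundary, and put
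$$\mathcal N=\int_{\mathcal A}|\nabla_\ab u|^2\,dx+\int_{D(0,R)}\Big((f^2-|\psi|^2)^2+h^{-1}(\curl\ab)^2\Big)\,dx\,.$$

\begin{lem}\label{lem:excess}
If $\kappa$ is large, then $\mathcal N\leq C|m|/R$ and $|m|\leq C\sqrt{R\,\mathcal N}$.
\end{lem}

\begin{proof}
Let $J=\im(\overline u\,\nabla_\ab u)$. Consider first a smooth configuration for which $\psi$ vanishes near the origin. We expand the energy and use the first equation in \eqref{eq:radial}, multiplied by $f|u|^2$, together with the last one. This gives
$$\mathcal E(\psi,\Ab)-e(n)=\int\Big(f^2|\nabla_\ab u|^2+2F'J_\vartheta+\frac\lambda2f^4(1-|u|^2)^2+h^{-1}(\curl\ab)^2+2\big(F(R)-F\big)\curl\ab\Big)\,.$$
We integrate the second term by parts, using $\curl J=2\im(\overline{\nabla_{\ab,1}u}\,\nabla_{\ab,2}u)-|u|^2\curl\ab$. The right side is then at least
\begin{multline*}
\int\Big((f^2-2|F|)|\nabla_\ab u|^2+\frac\lambda2f^4(1-|u|^2)^2-2F(1-|u|^2)\curl\ab+h^{-1}(\curl\ab)^2\Big)\\
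+2F(R)\oint_{r=R}(J+\ab)\cdot e_\vartheta\,.
\end{multline*}
Since $2|F|\leq f^2$, the third term is absorbed by its two neighbors when $h$ is small. Lemma~\ref{lem:radial} gives
\begin{equation}\label{eq:excess}
\mathcal E(\psi,\Ab)-e(n)\geq c\,\mathcal N+2F(R)\oint_{r=R}(J+\ab)\cdot e_\vartheta\,.
\end{equation}
A logarithmic cut-off at the origin converges in $H^1$ and changes nothing in $\mathcal A$. So \eqref{eq:excess} holds for the minimizer, for which its left side is nonpositive.

In $\mathcal A$, put $w=J/|u|^2=\nabla\arg u-\ab$. Then $\curl w=-\curl\ab$ and $|\nabla_\ab u|^2=|\nabla|u||^2+|u|^2|w|^2$. Let $\zeta$ be a radial function with bounded gradient, equal to $1$ at $r=R$ and to $0$ at $r=R-\delta$. Then
$$\oint_{r=R}(J+\ab)\cdot e_\vartheta=2\pi m+\int_{\mathcal A}\curl\big(\zeta(|u|^2-1)w\big)\,dx\,.$$
By the Cauchy-Schwarz inequality, the last integral is at most $C\mathcal N$ in absolute value. Inserting this in \eqref{eq:excess} and using \eqref{eq:FR}, we get $\mathcal N\leq C|m|/R$.

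Finally, for $R-\delta<\varrho<R$,
$$2\pi m=\oint_{r=\varrho}w\cdot e_\vartheta+\int_{D(0,\varrho)}\curl\ab\,dx\,.$$
Averaging over $\varrho$ and applying the Cauchy-Schwarz inequality, we get $|m|\leq C\sqrt{R\,\mathcal N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assertion (1)]
Choose $n_0$ with $e(n_0)\leq e_*+1/R$, and apply Lemma~\ref{lem:excess} with this integer. The two inequalities give $|m|\leq C$. The integer $n=n_0+m$ is the degree of $\psi$ on the boundary, and by \eqref{eq:FR} it satisfies $e(n)\leq e_*+C/R$.

We may therefore apply Lemma~\ref{lem:excess} again, with $n$ in place of $n_0$. This time the degree of $u$ is zero, so $\mathcal N=0$. Thus $|\psi|=f$ and $\curl\Ab=B_*$, and after a gauge transformation $\ab=0$. By the second equation in \eqref{eq:EL}, the two configurations carry the same current, so $f^2\nabla\arg u=0$. Hence $u$ is a constant of modulus one, and $(\psi,\Ab)$ is gauge equivalent to $(\psi_*,\Ab_*)$. The estimate of $n$ is the one in Lemma~\ref{lem:radial}, since $\pi R^2=\kappa H|\Omega|$.
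\end{proof}

\end{document}
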